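\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{mainthm}{\sc Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Mel}{\mathcal{M}}
\newcommand{\Ham}{\operatorname{Ham}_c}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bmu}{\overline{\mu}}
\newcommand{\eps}{\varepsilon}

\title[Hiding the Calabi invariant]{Hiding the Calabi invariant from periodic orbits, with an application to the non-existence of Weyl laws}
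\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hutchings' inequality between mean action and the Calabi invariant comes from a Weyl law: in dimension three, the contact volume is a limit of normalized spectral invariants carried by closed Reeb orbits. We prove that no such law exists on any closed contact manifold of dimension at least $13$. Starting from any contact form, one can make the volume arbitrarily large while changing all monotone spectral invariants at once by a factor of at most $1+\eps$. The reason is a flexibility property of the Calabi invariant on balls of dimension at least $12$. We derive it from the lantern relation, applied in all coordinate planes simultaneously.
\end{abstract}

\maketitle

\section{Introduction}

Equip $\C^m$ with $\omega=\sum dx_j\wedge dy_j$ and the primitive $\beta=\frac12\sum(x_jdy_j-y_jdx_j)$. Put $p_j=\pi|z_j|^2$, $|p|=p_1+\dots+p_m$ and $B(r)=\{|p|<r\}$. A smooth Hamiltonian $H=(H_t)_{t\in[0,1]}$ has a vector field given by $\iota_{X_H}\omega=dH_t$, a flow $\phi_H^t$ and a time-one map $\phi_H$. Its \emph{action} is the function
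\[
\sigma_H=\int_0^1\big(H_t+\beta(X_H)\big)\circ\phi_H^t\,dt,\qquad\text{so that}\qquad \phi_H^*\beta-\beta=d\sigma_H .
\]
The Hamiltonian $H_\alpha=\alpha(1-|p|)$ generates the rotation by $2\pi\alpha$ and has constant action $\alpha$. Let $\mathcal H_\alpha$ be the set of Hamiltonians on $B(1)$ that equal $H_\alpha$ near the boundary. For $H\in\mathcal H_\alpha$, the \emph{mean action} of a periodic point of $\phi_H$ is the average of $\sigma_H$ over its orbit. The \emph{Calabi invariant} $\V(H)$ is the average of $\sigma_H$ over $B(1)$.

\begin{rem}\label{facts}
We use the following standard facts without comment.
\begin{itemize}
\item $\V(H)$ is $m+1$ times the average of $H$. For compactly supported $H$ we have $\int\sigma_H\,\omega^m=(m+1)\iint H_t\,\omega^m dt$.
\item The flow $\phi_H^t\phi_K^t$ is generated by $H\#K=H_t+K_t\circ(\phi_H^t)^{-1}$, and $\sigma_{H\#K}=\sigma_H\circ\phi_K+\sigma_K$.
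\item For $a>0$ put $H^{(a)}(z)=a^{-1}H(\sqrt a\,z)$. Its flow is conjugate to that of $H$ by a dilation, and its action is $(\sigma_H)^{(a)}$.
\item An autonomous Hamiltonian $f$ is \emph{toric} if it is a function of $p=(p_1,\dots,p_m)$. Toric flows commute, and $\sigma_f=f-p\cdot\nabla f$.
\end{itemize}
\end{rem}

For the disc, periodic orbits control the Calabi invariant. We state this for the inverse of the map considered in \cite{Hut}.

\begin{thm}[\cite{Hut}]\label{hut}
Let $m=1$ and $H\in\mathcal H_\alpha$. If $\V(H)>\alpha$, then the supremum of the mean actions of the periodic points of $\phi_H$ is at least $\V(H)$.
\end{thm}

Pirnapasov \cite{Pir} removed the boundary condition and deduced that a pseudo-rotation has the same Calabi invariant as the corresponding rotation. See \cite{LC,PP,ACPS} for later work on surfaces. The proof of Theorem \ref{hut} rests on the Weyl law for embedded contact homology \cite{CHR}, as does the smooth closing lemma \cite{Irie}. Our aim is to show that this mechanism does not exist in high dimensions.

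A Weyl law gives information that survives when the Hamiltonian is increased. Let $\alpha$ be irrational. Call $H'\in\mathcal H_\alpha$ \emph{$N$-trivial} if it is joined to $H_\alpha$ by a smooth path in $\mathcal H_\alpha$ along which the origin is the only periodic point of period at most $N$ and has action $\alpha$. For $m=1$ and $H\in\mathcal H_\alpha$,
\begin{equation}\label{stable}
\text{if for every $N$ some $H'\ge H$ is $N$-trivial, then }\V(H)\le\alpha .
\end{equation}
To see this, collapse the boundary of the disc to a point and let $c_d$ be a degree $d$ spectral invariant of periodic Floer homology on the resulting sphere. Monotonicity, continuity and spectrality give $c_d(H)\le c_d(H')=c_d(H_\alpha)$ for $N\ge d$. Now apply the Weyl law of \cite{CPZ,EH}. Our first result is that \eqref{stable} fails, by an arbitrarily large amount, in dimension $12$ and higher.

\begin{mainthm}\label{A}
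Let $m\ge6$, let $\alpha$ be irrational and let $V>0$. There is $H\in\mathcal H_\alpha$ with $\V(H)\ge V$ such that, for every $N$, some $N$-trivial Hamiltonian $H'$ satisfies $H'\ge H$ everywhere.
\end{mainthm}

The point is that $H$ does not depend on $N$. For a single $N$ one can hide any amount of Calabi invariant in a tiny ball, in every dimension.

We deduce Theorem \ref{A} from a statement about the order on Hamiltonian isotopies \cite{EP2}. Let $\G$ be the group of homotopy classes, with fixed ends, of compactly supported Hamiltonian isotopies of $\C^m$, and let $[H]\in\G$ be the class of the flow of $H$. Write $\gamma\preceq\gamma'$ if $\gamma^{-1}\gamma'$ is generated by a nonnegative Hamiltonian. Thus $[H]\preceq\gamma'$ exactly when $\gamma'=[K]$ for some $K\ge H$. This relation is transitive and invariant under left and right multiplication.

A piecewise smooth path $H^u$, $u\in[0,1]$, of compactly supported Hamiltonians is \emph{increasing} if on each piece either $\partial_uH^u\ge0$ or $\phi_{H^u}$ is independent of $u$. In that case $[H^0]\preceq[H^1]$. Fix a smooth nonincreasing function $b\colon[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and supported in $[0,2)$, and put $b_a=b(|p|/a)$. Note that $\sigma_{b_a}\ge b_a\ge0$.

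\begin{thm}\label{key}
Let $m\ge6$. There is $C>0$ with the following property. For every $V>0$ there is a function $G=Ab_a$, with $A>0$, $0<a<\frac12$ and $\int G\,\omega^m\ge V$, such that for every $\delta\in(0,1)$ there are $M>0$ and an increasing path
\[
\text{from}\quad G\quad\text{to}\quad Cb_1+Mb_\delta .
\]
All Hamiltonians on this path are supported in $B(2)$ and have action at least $-C$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{A}]
Put $F=G-Cb_1$ and $T=Mb_\delta$. Theorem \ref{key} gives $[F]\preceq[T]$, with all supports in $B(2)$. Hence there is $K\ge F$ that is joined to $T$ by a path of Hamiltonians supported in $B(2)$ with constant time-one map. Using a fixed dilation and translation, move $B(2)$ and all these Hamiltonians into a ball with centre $z_0$ whose closure lies in $B(1)\setminus\{0\}$. Keeping the same letters, put
\[
H=H_\alpha\#F,\qquad H'=H_\alpha\#K\ge H .
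\]
Since $C$ does not depend on $G$, we can choose $G$ so that $\V(H)\ge V$.

Given $N$, choose $\delta$ so small that $T$ is supported in a ball $U$ around $z_0$ with $\phi_{H_\alpha}^j(U)\cap U=\emptyset$ for $1\le j\le N$. Join $H_\alpha$ to $H'$ by the path $H_\alpha\#(uT)$, followed by the path that deforms $T$ to $K$. Every time-one map on the way is the rotation composed with a map supported in $U$. A point of $U$ therefore does not return to $U$ within $N$ steps, and orbits that avoid $U$ are orbits of the rotation. Near the origin nothing changes. So $H'$ is $N$-trivial.
\end{proof}

\subsection*{Application to Weyl laws}
Let $(Y,\xi)$ be a closed cooriented contact manifold of dimension $2m+1$. For a contact form $\lambda$ put $\vol(\lambda)=\int_Y\lambda\wedge d\lambda^m$, and let $\Spec(\lambda)$ be the set of finite sums of periods of closed Reeb orbits, including $0$. A \emph{selector} is a function $c$ on the set of contact forms for $\xi$ such that
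\begin{enumerate}
\item $c(a\lambda)=a\,c(\lambda)$ for constants $a>0$,
\item $c(e^g\lambda)\ge c(\lambda)$ for functions $g\ge0$,
\item $c(\lambda)\in\Spec(\lambda)$.
\end{enumerate}
In dimension three there are selectors $c_k$ with $c_k(\lambda)^2/2k\to\vol(\lambda)$; see \cite{CHR,Sur}. In higher dimensions, Hutchings \cite{Sur} points out that the index formula stands in the way of the same construction. We show that no other construction can succeed.

\begin{mainthm}\label{B}
Let $(Y,\xi)$ be a closed cooriented contact manifold of dimension $2m+1\ge13$. For every contact form $\lambda_0$ for $\xi$ and all $\eps,V>0$, there is a contact form $\lambda$ for $\xi$ such that $\vol(\lambda)\ge V$ and
\[
c(\lambda_0)\le c(\lambda)\le(1+\eps)\,c(\lambda_0)\qquad\text{for every selector }c .
\]
In particular, there are no selectors $c_k$ and constants $a_k>0$ such that $c_k(\lambda)/a_k\to\vol(\lambda)^{1/(m+1)}$ for all $\lambda$.
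\end{mainthm}

The theorem also excludes a Weyl law that holds only up to constant factors. For the standard sphere, it shows that symplectic capacities represented by sums of periods cannot recover in this way the volume of star-shaped domains in $\R^{2n}$, $n\ge7$.

Here is the idea of the proof of Theorem \ref{key}. The lantern relation moves Calabi invariant from a disc into smaller discs, up to an error caused by two maps that do not commute. In the order $\preceq$, such an error is bounded by a half twist that displaces the supports of the two maps. In $\C^m$, one half twist in one coordinate plane pays for lantern relations in all $m$ planes. For $m\ge6$ the gain exceeds the cost, and iterating over all scales pushes the Calabi invariant into a point.

\begin{rem}
Bounding commutators by a displacing map is a classical device in Hofer geometry \cite{EP1}, and the use of commuting subgroups to merge commutators is familiar from \cite{BIP}. The word in Lemma \ref{half} is a form of the identity behind the sharp commutator estimates of Culler and Bavard; see \cite{Cal}. Hiding volume from orbits of bounded period is the basis of the examples with large systolic ratio in \cite{ABHS,Sag}, and the passage from Hamiltonians to contact forms in Section \ref{contact} follows \cite{ABHS}. Related flexibility for symplectic embeddings in dimension at least six was found in \cite{Guth,OAI}; we do not use those results.
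\end{rem}

\begin{rem}
We do not decide whether the inequality of Theorem \ref{hut} for a single smooth map, or the smooth closing lemma, holds in high dimensions. Theorem \ref{B} shows that neither can come from a Weyl law. The cases $2\le m\le5$ of our theorems are also left open.
\end{rem}

\section{Lanterns, half twists and monotone measures}

Let $Q=[0,\infty)^m$. We identify compactly supported smooth functions on $Q$ with toric Hamiltonians, and put
\[
\N=\{f\in C_c^\infty(Q): [f]\preceq1\}.
\]
This set is closed under addition and under $f\mapsto f^{(a)}$. A positive Radon measure $\mu$ on $Q$ is \emph{monotone} if $\int f\,d\mu\le0$ for all $f\in\N$ and every hyperplane $\{p_j=r\}$ with $r>0$ has measure zero. In this section we fix such a measure and prove one inequality for it, Proposition \ref{ineq}.

For $R\in(0,\infty)^m$ let $P(R)=\prod[0,R_j]$. The same symbol denotes the corresponding closed polydisc. Put $v(R)=\mu(P(R))$, and for a compactly supported continuous function $k$ on $[0,\infty)$ put
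\[
I_i(k;R)=\int k(p_i)\prod_{j\ne i}\mathbf 1_{[0,R_j]}(p_j)\,d\mu .
\]
We will use the following functions of one variable:
\begin{gather*}
\ell_r(p)=\max(r-p,0),\qquad e_r=\tfrac12\ell_{2r}-2\ell_r,\\
L_{a_1,a_2,a_3}=\ell_{a_1+a_2+a_3}-\sum_{i<j}\ell_{a_i+a_j}+\sum_i\ell_{a_i}.
\end{gather*}

We begin in the plane. Let $D(r)$ be the open round disc of area $r$. By the theorems of Smale and Moser, $\Ham(D(r))$ is contractible, and it acts transitively on the area-preserving embeddings of a given closed disc into $D(r)$. A \emph{twist with profile $k$} is a conjugate in $\Ham(D(r))$ of the time-one map of a function $k(p)$, where $k\in C_c^\infty([0,r))$. A \emph{multitwist} $x$ is a product of commuting twists, and its profile $k_x$ is the sum of their profiles. We regard the factorization as part of the data.

Call a continuous function $k$ an \emph{$r$-defect} if for every $\eps>0$ there are multitwists $x,y,z\in\Ham(D(r))$ such that
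\begin{itemize}
\item $|k_z-k_x-k_y-k|\le\eps$, and
\item $z^{-1}xy$ is generated by a Hamiltonian supported in $D(r)$ and bounded by $\eps$ in absolute value.
\end{itemize}
The zero function is an $r$-defect.

\begin{lem}\label{lantern}
Suppose that $a_1+a_2+a_3\le r$ and that $k_i$ is an $a_i$-defect for $i=1,2,3$. Then $L_{a_1,a_2,a_3}+k_1+k_2+k_3$ is an $r$-defect.
\end{lem}

\begin{proof}
Let $S$ be a disc with three holes, of area $1$. The lantern relation \cite[Proposition 5.1]{FM} states that, up to isotopy relative to $\partial S$,
\[
t_{12}t_{23}=t_{13}^{-1}t_0t_1t_2t_3 .
\]
Here all maps are Dehn twists of the same handedness. The curve of $t_0$ is parallel to the outer boundary, that of $t_i$ surrounds the $i$-th hole, and that of $t_{ij}$ is a suitable curve surrounding holes $i$ and $j$. Represent each twist by a monotone area-preserving shear in an annulus in the interior of $S$. Choose the five annuli on the right-hand side pairwise disjoint, and put $x_0=t_{12}$, $y_0=t_{23}$, $z_0=t_{13}^{-1}t_0t_1t_2t_3$.

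By Moser's argument, $z_0^{-1}x_0y_0$ is the time-one map of an area-preserving isotopy supported in the interior of $S$. The boundary circles generate $H_1(S)$, so this isotopy has a Hamiltonian $W_t$ that is locally constant near $\partial S$. Normalize it to vanish near the outer boundary.

Now multiply the area form of $S$ by a small $\eta>0$, fill the $i$-th hole with a disc of area $a_i-\eta$, and embed the resulting disc in $D(r)$. Extend all maps by the identity. Each of the seven shears is then conjugate to the time-one map of a function of $p$ that vanishes outside a circle, has slope in $[-1,0]$ on an annulus of area at most $\eta$, and has slope $-1$ inside this annulus. Its profile is therefore within $O(\eta)$ of $\ell_a$, where $a$ is the sum of the $a_i$ that it surrounds. Hence
\[
k_{z_0}-k_{x_0}-k_{y_0}=L_{a_1,a_2,a_3}+O(\eta),
\]
and $z_0^{-1}x_0y_0$ is generated by $\eta W$, extended by constants.

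All these maps are the identity on the three filling discs. Take multitwists $x_i,y_i,z_i$ as in the definition of the defect $k_i$. For small $\eta$ they fit into the $i$-th filling disc, together with their conjugating maps and their small Hamiltonian. The products $x_0x_1x_2x_3$, $y_0y_1y_2y_3$ and $z_0z_1z_2z_3$ are the required multitwists.
\end{proof}

For $\gamma\in\G$ define
\[
\bmu(\gamma)=\inf\Big\{\int f\,d\mu:\ f\in C_c^\infty(Q),\ \gamma\preceq[f]\Big\}.
\]
If $f,f'$ are toric and $[f']\preceq[f]$, then $f'-f\in\N$. Hence $\bmu([f])=\int f\,d\mu$. The function $\bmu$ is monotone, and it is finite because every Hamiltonian lies between two toric ones. Since toric flows commute, $\bmu(\gamma\gamma')\le\bmu(\gamma)+\bmu(\gamma')$. In particular, conjugation by a fixed element changes $\bmu$ by a bounded amount.

\begin{lem}\label{half}
Given $R$, an index $l$ and $\eta>0$, there is a constant $C_1$ with the following property. If $X,Y\in\G$ are generated by Hamiltonians supported in $P(R)$, then for all $N\ge1$
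\[
\bmu\big((XY)^{2N}\big)\le2\bmu(X^N)+\bmu(Y^{2N})+2N\big(I_l(e_{R_l};R)+\eta\big)+C_1 .
\]
\end{lem}

\begin{proof}
We first construct $\theta\succeq1$ whose time-one map displaces $P(R)$ from itself, and such that
\begin{equation}\label{theta}
\bmu(\theta^n)\le n\big(I_l(e_{R_l};R)+\eta\big)+O(1)\qquad(n\ge1).
\end{equation}
Write $r=R_l$ and let $\eps>0$ be small. There is an area-preserving embedding $\iota$ of $\overline{D(r)}$ into the open upper half-plane with $p\circ\iota\le2p+\eps$. It sends concentric circles to nested curves close to the boundaries of half-discs; see \cite[Section 3.1]{Sch}. Choose the following smooth functions:
\begin{itemize}
\item $g$, supported in $[0,r)$ and $\eps$-close to $\ell_r$, with $0\le g\le\ell_r$;
\item $h\ge0$, supported in $[0,2r+3\eps]$ and $2\eps$-close to $\frac12\ell_{2r}$, with $h(p)=r+\eps-p/2$ on $[0,2r+\eps]$;
\item functions $\chi,\chi'$ of $(p_j)_{j\ne l}$ with values in $[0,1]$, supported in $\prod_{j\ne l}[0,R_j+\eps]$, with $\chi=1$ on $\prod_{j\ne l}[0,R_j]$ and $\chi'=1$ near $\supp\chi$.
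\end{itemize}
Define functions of $z_l$ by $g_+=g\circ p\circ\iota^{-1}$, extended by zero, and $g_-(z_l)=g_+(-z_l)$. They have disjoint supports, and $g_++g_-\le h(p_l)$ by the choice of $\iota$. Therefore
\[
\theta_1=[h\chi']\,[(g_++g_-)\chi]^{-1}\succeq1 .
\]
On $\{p_l\le2r+\eps\}\times\supp\chi$, the first factor acts by $z_l\mapsto-z_l$ and fixes the other coordinates. So it preserves the function $(g_++g_-)\chi$, the two factors commute, and
\[
\theta_1^n=[nh\chi']\,[-ng_+\chi]\,[-ng_-\chi].
\]
The functions $g_\pm\chi$ are conjugate to $g\chi$ by fixed elements of $\G$. Hence $\bmu(\theta_1^n)\le n\int(h\chi'-2g\chi)\,d\mu+O(1)$, and the integral tends to $I_l(e_r;R)$ as $\eps\to0$. The second factor of $\theta_1$ preserves $(\iota\times\mathrm{id})(P(R))$, and the first moves this set into $\{\operatorname{Im}z_l<0\}$. Thus a conjugate $\theta$ of $\theta_1$ has all the required properties.

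For $w$ in the group generated by $X$ and $Y$, write $w'=\theta w\theta^{-1}$. Primed and unprimed elements commute, because their supports are disjoint. Moreover $w\,w'^{-1}\theta=w\theta w^{-1}\succeq1$, so $w\,w'^{-1}\succeq\theta^{-1}$. Multiplying $2N$ such inequalities gives
\[
(w_{2N}\cdots w_1)'\preceq\theta^{2N}\,w_1\cdots w_{2N}.
\]
Take $w_j=X^{-\lfloor(j-1)/2\rfloor}\,Y\,X^{\lfloor j/2\rfloor}$. Then
\[
w_1\cdots w_{2N}=Y^{2N}X^N,\qquad w_{2N}\cdots w_1=X^{-N}(XY)^{2N},
\]
and so $\big((XY)^{2N}\big)'\preceq(X^N)'\,\theta^{2N}Y^{2N}X^N$. Apply $\bmu$ and use \eqref{theta}. The additive constant depends only on $\theta$.
\end{proof}

The right-hand side of the next inequality has one term, while the left-hand side has $m$ terms. This is where the dimension enters.

\begin{prop}\label{ineq}
If $k_i$ is an $R_i$-defect for $i=1,\dots,m$, then for every $l$
\[
\sum_{i=1}^mI_i(k_i;R)\le I_l(e_{R_l};R).
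\]
\end{prop}

\begin{proof}
The group $\Gamma=\prod\Ham(D(R_i))$ is generated by \emph{split} Hamiltonians $K_t(z)=\sum K_{i,t}(z_i)$, where $K_{i,t}$ has compact support in $D(R_i)$. We first cut these off. For small $\eps>0$ let $\chi=\prod\chi_j(p_j)$, where $\chi_j$ takes values in $[0,1]$, equals $1$ on $[0,R_j]$ and is supported in $[0,R_j+\eps]$. Put
\[
K^\sharp_t(z)=\chi(z)\,K_{t\chi(z)}(z).
\]
The function $\chi$ Poisson commutes with every split function, so it behaves as a constant in all brackets. In particular, the flow of $K^\sharp$ preserves $\chi$, and at time $t$ it acts on split functions as $\phi_K^{t\chi}$ does. It follows that $(K\#K')^\sharp=K^\sharp\#K'^\sharp$.

Suppose that $K$ generates a loop in $\Gamma$. Choose a contraction $g_{u,t}$ of this loop, with $g_{0,t}=g_{u,0}=g_{u,1}=\mathrm{id}$. Let $K_{u,t}$ and $F_{u,t}$ be its split Hamiltonians in the directions $t$ and $u$, so that $F_{u,0}=F_{u,1}=0$. They satisfy the compatibility equation $\partial_uK-\partial_tF=\{K,F\}$, with the appropriate sign convention for the bracket. The pair $\chi K_{u,t\chi}$, $F_{u,t\chi}$ satisfies the same equation. Hence $[K^\sharp]$ is also generated by the Hamiltonian $u\mapsto F_{u,\chi(z)}(z)$. This Hamiltonian is bounded independently of $\eps$ and vanishes where $\chi\in\{0,1\}$. Since the hyperplanes $\{p_j=R_j\}$ are null sets, $\bmu([K^\sharp]^{\pm1})\to0$ as $\eps\to0$.

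Consequently
\[
\bmu_R(\phi_K)=\limsup_{\eps\to0}\bmu([K^\sharp])
\]
is a well-defined subadditive function on $\Gamma$. It satisfies $|\bmu_R(\phi_K)|\le v(R)\sup|K|$, and it equals $\sum_iI_i(h_i;R)$ if $K=\sum h_i(p_i)$.

Let $x=(x_1,\dots,x_m)$ be a tuple of multitwists, and put $J(x)=\sum_iI_i(k_{x_i};R)$. Then $x^N$ is a product of a fixed number of toric maps, each conjugated by a fixed element. So $\bmu_R(x^{\pm N})\le\pm NJ(x)+O(1)$. Since $\bmu_R(x^N)+\bmu_R(x^{-N})\ge0$, we obtain
\begin{equation}\label{multi}
\bmu_R(x^N)=NJ(x)+O(1).
\end{equation}

Let $\eta>0$, and choose tuples $x,y,z$ as in the definition of the defects $k_i$, with accuracy $\eta$. The element $z^{-N}(xy)^N$ is a product of $N$ conjugates of $z^{-1}xy$, so it is generated by a split Hamiltonian bounded by $Nm\eta$. Thus
\begin{equation}\label{lower}
\bmu_R\big((xy)^{2N}\big)\ge2N\big(J(z)-m\eta\,v(R)\big)+O(1).
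\end{equation}
Fix $R'$ with $R'_j>R_j$ for all $j$. Apply Lemma \ref{half} for $R'$ to the cut-off versions of $x$ and $y$. Let $\eps\to0$, insert \eqref{multi} and \eqref{lower}, and then let $N\to\infty$. The result is
\[
J(z)-J(x)-J(y)\le I_l(e_{R'_l};R')+\eta+m\eta\,v(R).
\]
Finally let $\eta\to0$ and $R'\to R$.
\end{proof}

\section{Proof of Theorem \ref{key}}

Let $m\ge6$. We first choose an exponent. The functions
\[
\mathsf A(q)=(1+3^{1-q})\big(1-3(\tfrac23)^q+3(\tfrac13)^q\big),\qquad \mathsf B(q)=2^{q-1}-2
\]
vanish at $q=2$. Their derivatives there are $\frac43(\log3-\frac43\log2)$ and $2\log2$. So the inequality $6\mathsf A'(2)>\mathsf B'(2)$ is equivalent to $3^{12}>2^{19}$, that is, to $531441>524288$. Fix $q>2$ with
\begin{equation}\label{q}
6\mathsf A(q)>\mathsf B(q)>0,
\end{equation}
and put $s=mq-1$. Note that $s>m$.

In the first two claims, $\mu$ is a monotone measure that is \emph{homogeneous of degree $s$}, so that $v(aR)=a^sv(R)$. We write $R[i\to r]$ for the vector obtained from $R$ by replacing $R_i$ with $r$.

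\begin{claim}\label{growth}
There is a constant $C_2$ such that $v(R)\le C_2R_1\cdots R_m$ whenever $\min_jR_j=1$.
\end{claim}

\begin{proof}
Let $R_l=1$ and $i\ne l$. It suffices to prove $v(R)\le\mathrm{const}\cdot R_i\,v(R[i\to1])$ with a constant that depends only on $s$, and then to apply this to each $i\ne l$ in turn. Put $\Phi(r)=I_i(\ell_r;R)$. Then
\begin{equation}\label{Phi}
\tfrac r2\,v(R[i\to r/2])\le\Phi(r)\le r\,v(R[i\to r]).
\end{equation}
By Lemma \ref{lantern}, both $L_{r,r,2r}$ and $L_{r,r,r}$ are $4r$-defects, and
\[
L_{r,r,2r}+2L_{r,r,r}=\ell_{4r}-6\ell_{2r}+8\ell_r .
\]
Apply Proposition \ref{ineq} to each of them, with the vector $R[i\to4r]$ and with zero defects in the other planes. Using $e_1\le\mathbf 1_{[0,2]}$, homogeneity and \eqref{Phi}, we get
\begin{align*}
\Phi(4r)-6\Phi(2r)+8\Phi(r)&\le3\,v\big(R[i\to4r][l\to2]\big)\\
&\le3\cdot8^s\,v(R[i\to r/2])\le6\cdot8^s\,\Phi(r)/r .
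\end{align*}
Put $\Psi(r)=\Phi(2r)-2\Phi(r)\ge0$ and $\Theta(r)=\max(\Psi(r),2\Phi(r))$. The left-hand side above equals $\Psi(2r)-4\Psi(r)$, and $2\Phi(2r)=4\Phi(r)+2\Psi(r)\le4\Theta(r)$. Therefore
\[
\Theta(2r)\le4(1+8^s/r)\,\Theta(r).
\]
The product $\prod_{n\ge0}(1+8^s2^{-n})$ converges, and $\Theta(1)\le\Phi(2)\le2^{s+1}v(R[i\to1])$. Hence $\Phi(2^n)\le\mathrm{const}\cdot4^nv(R[i\to1])$. The first inequality in \eqref{Phi} now gives the desired bound.
\end{proof}

\begin{claim}\label{zero}
The measure $\mu$ is zero.
\end{claim}

\begin{proof}
Suppose not. Then $v(R)>0$ for all $R$, by homogeneity. Let $dR$ denote a Haar measure on the multiplicative group $(0,\infty)^m$ modulo scalars, and put
\[
Z_i=\int R_i\,v(R)\,(R_1\cdots R_m)^{-q}\,dR .
\]
The integrand is invariant under scalars because $1+s=mq$. If $R$ is normalized by $\min R_j=1$, Claim \ref{growth} bounds the integrand by $C_2\prod R_j^{2-q}$. Since $q>2$, it follows that $0<Z_i<\infty$.

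By Fubini's theorem, $I_i(\ell_{aR_i};R)=R_i\int_0^av(R[i\to tR_i])\,dt$. Invariance of the Haar measure then gives
\begin{equation}\label{mellin}
\int I_i(\ell_{aR_i};R)\,(R_1\cdots R_m)^{-q}\,dR=Z_i\int_0^at^{q-1}dt=\frac{a^q}{q}\,Z_i .
\end{equation}
Two applications of Lemma \ref{lantern} show that
\[
L_{r/3,r/3,r/3}+3L_{r/9,r/9,r/9}=(\ell_r-3\ell_{2r/3}+3\ell_{r/3})+3(\ell_{r/3}-3\ell_{2r/9}+3\ell_{r/9})
\]
is an $r$-defect. Use it with $r=R_i$ in every plane in Proposition \ref{ineq}, and integrate by means of \eqref{mellin}. We obtain
\[
\mathsf A(q)\sum_{i=1}^mZ_i\le\mathsf B(q)\,Z_l\qquad\text{for every }l .
\]
For the smallest $Z_l$ this contradicts \eqref{q}, because $m\ge6$.
\end{proof}

We now dualize. For $g\in C_c^\infty(Q)$ and $p\ne0$ put
\[
\Mel g(p)=\int_0^\infty g(tp)\,t^{s-1}dt,\qquad Sg(p)=\sum_{j\in\Z}2^{sj}g(2^jp).
\]
Note that $Sg(2p)=2^{-s}Sg(p)$.

\begin{claim}\label{f}
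There are $f\in\N$ and $\kappa>0$ such that $Sf\ge\kappa|p|^{-s}$ and $S\sigma_f>0$ on $Q\setminus\{0\}$.
\end{claim}

\begin{proof}
Let $\Delta=\{p\in Q:|p|=1\}$, and consider the convex cone in $C(\Delta)$ generated by the functions $\Mel g$ with $g\in\N$. Suppose that it contains no strictly positive function. By the Hahn--Banach theorem there is then a probability measure $\nu$ on $\Delta$ with $\int\Mel g\,d\nu\le0$ for all $g\in\N$. The image of $t^{s-1}dt\otimes\nu$ under $(t,p)\mapsto tp$ is a nonzero monotone measure, homogeneous of degree $s$. This contradicts Claim \ref{zero}.

So the cone contains a strictly positive function. After making its coefficients rational and clearing denominators, we obtain $f_*\in\N$ with $\Mel f_*>0$. Integration by parts gives $\Mel\sigma_{f_*}=(s+1)\Mel f_*>0$. For every $g$ we have
\[
\Mel g=\int_1^2a^s\,S(g^{(a)})\,da .
\]
Approximate this integral by a finite sum with positive rational coefficients, uniformly on $\{1\le|p|\le2\}$, for both $g=f_*$ and $g=\sigma_{f_*}$. Clearing denominators gives a finite sum $f$ of functions $f_*^{(a)}$ for which $Sf$ and $S\sigma_f$ are positive on that compact set. We have $f\in\N$, and the scaling rule for $S$ finishes the proof.
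\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Take $f$ from Claim \ref{f}. Since $[f]\preceq1$, some Hamiltonian $\Lambda\ge f$ generates a contractible loop. Linear interpolation from $f$ to $\Lambda$, followed by a contraction of this loop, is an increasing path $K^u$ from $f$ to $0$. After replacing $f$ by $f^{(a)}$ for large $a$ and adjusting $\kappa$, we may assume that all $K^u$ are supported in $B(1)$. Let $C_0$ bound $|f|$ and all $|\sigma_{K^u}|$, and put $C=4C_0$.

For $a<\frac12$ let $G=\kappa(2a)^{-s}b_a$. Then $G\le\kappa|p|^{-s}$, and $\int G\,\omega^m$ is a positive multiple of $a^{m-s}$. Since $s>m$, we can fix $a$ so that this integral is at least $V$.

Given $\delta$, choose $J$ with $2^{-J}\le\delta$ and put
\[
f_j=f^{(2^j)},\qquad N_j=2^{(s+1)j},\qquad F=\sum_{j=0}^JN_jf_j=\sum_{j=0}^J2^{sj}f(2^j\,\cdot\,).
\]
On $\{|p|\ge\delta\}$, the terms of $Sf$ and $S\sigma_f$ with $j>J$ vanish, and those with $j<0$ sum to at most $C_0$ in absolute value. Hence
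\begin{equation}\label{F}
F\ge\kappa|p|^{-s}-C_0\quad\text{and}\quad\sigma_F\ge-C_0\qquad\text{on }\{|p|\ge\delta\}.
\end{equation}
Choose $M\ge\sup(G+|F|+|\sigma_F|)$. Call a tuple $n=(n_0,\dots,n_J)$ of nonnegative integers \emph{balanced} if there is $t\in[0,1]$ with $|n_j-tN_j|\le1$ for all $j$. For such a tuple put
\[
g_n=Cb_1+Mb_\delta+\sum_jn_jf_j .
\]
Since $|f_j|,|\sigma_{f_j}|\le2^{-j}C_0$, the sum $\sum n_jf_j$ differs from $tF$ by at most $2C_0$, both in value and in action. By \eqref{F} and the choice of $M$,
\begin{equation}\label{bal}
\sigma_{g_n}\ge-3C_0\qquad\text{for every balanced }n .
\end{equation}

For $n_j=\lceil N_j\rceil$ we have $g_n\ge G$. Indeed, this follows from the choice of $M$ where $|p|\le\delta$, from \eqref{F} where $\delta\le|p|\le1$, and from $G=f_j=0$ where $|p|\ge1$. The first piece of our path is the linear interpolation from $G$ to this $g_n$. Its action is at least $-3C_0$, because the action is linear in toric Hamiltonians.

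We can pass from $(\lceil N_j\rceil)_j$ to the zero tuple through balanced tuples, lowering one entry by one at each step. To do so, follow $\lceil tN_j\rceil$ as $t$ decreases from $1$ to $0$, and perform simultaneous jumps one after another. Suppose that a step lowers the $j$-th entry and ends at $n$. Then
\[
u\mapsto g_n\#(K^u)^{(2^j)}
\]
is an increasing path from $g_n+f_j$ to $g_n$. It is supported in $B(2)$, and by \eqref{bal} its action is at least $-3C_0-C_0=-C$. The concatenation of these paths ends at $Cb_1+Mb_\delta$.
\end{proof}

\section{Proof of Theorem \ref{B}}\label{contact}

Let $c$ be a selector. Axioms (1) and (2) give $e^{\min g}c(\lambda)\le c(e^g\lambda)\le e^{\max g}c(\lambda)$, so $c$ is continuous. The set $\Spec(\lambda)$ has measure zero. Indeed, the periods, and hence their finite sums, are critical values of countably many smooth functions on finite-dimensional manifolds, so Sard's theorem applies; the argument of \cite[Lemma 2.2]{Irie} works in any dimension. Therefore
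\begin{equation}\label{const}
\text{$c$ is constant along any path of contact forms for $\xi$ with constant spectrum.}
\end{equation}
In particular, $c$ is invariant under contact isotopies.

A nondegenerate contact form has only countably many closed orbits. So, after increasing $\lambda_0$ slightly and decreasing $\eps$, we may assume that $\lambda_0$ has a Reeb orbit that is not closed. Take $C$ from Theorem \ref{key} and fix $\tau>4C$ with $e^{4C/\tau}\le1+\eps$. Since $V$ is arbitrary, we may multiply $\lambda_0$ by a large constant. Darboux's theorem then gives an embedded box $[0,1]\times\overline{B(2)}\subset Y$ on which
\[
\lambda_0=\tau\,dt+\beta,
\]
and whose core $[0,1]\times\{0\}$ lies on the non-closed orbit.

Call a Hamiltonian $H$ \emph{admissible} if it is supported in $B(2)$ and $\sigma_H>-\tau/4$. Fix a smooth function $\rho\colon[0,1]\to[0,1]$ that equals $0$ near $0$ and $1$ near $1$, with $0\le\rho'\le2$. Put $\hat H_t=\rho'(t)H_{\rho(t)}$, and define a function $h_H$ on the box by
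\[
h_H\big(t,\phi_{\hat H}^t(z)\big)=\rho(t)\sigma_H(z)-\int_0^t\big(\hat H_{t'}+\beta(X_{\hat H})\big)\big(\phi_{\hat H}^{t'}(z)\big)\,dt' .
\]
It is supported in the interior of the box. Let
\[
\lambda_H=\lambda_0+\hat H\,dt+dh_H .
\]
In the box, the kernel of $d\lambda_H$ is spanned by $\partial_t+X_{\hat H}$. At the point $(t,\phi^t_{\hat H}(z))$ we have
\begin{equation}\label{reeb}
\lambda_H(\partial_t+X_{\hat H})=\tau+\rho'(t)\sigma_H(z)\ge\tau/2 .
\end{equation}
So $\lambda_H$ is a contact form. Its Reeb orbit entering at $(0,z)$ leaves at $(1,\phi_H(z))$ after time $\tau+\sigma_H(z)$. Since $\phi_H$ determines $\sigma_H$, the spectrum of $\lambda_H$ depends only on $\phi_H$. Also
\begin{equation}\label{vol}
\vol(\lambda_H)=\vol(\lambda_0)+\int\sigma_H\,\omega^m .
\end{equation}

The set of admissible Hamiltonians is connected and simply connected. Indeed, a compact smooth family stays admissible under $H\mapsto H^{(a)}$ for $a\ge1$, and for large $a$ all the Hamiltonians $uH^{(a)}$, $u\in[0,1]$, are admissible. Gray's theorem along an admissible path from $0$ to $H$ gives a diffeomorphism $\psi$ such that $\psi^*\lambda_H$ is a contact form for $\xi$. By Gray's theorem with parameters and \eqref{const}, the number
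\[
\mathbf c(H)=c(\psi^*\lambda_H)
\]
does not depend on the path. It is continuous along smooth paths, and constant along those with constant time-one map.

\begin{claim}\label{mono}
If $H^u$, $u\in[0,1]$, is a smooth admissible path with $\partial_uH^u\ge-E$ for a constant $E\ge0$, then $\mathbf c(H^1)\ge e^{-4E/\tau}\,\mathbf c(H^0)$.
\end{claim}

\begin{proof}
Let $\psi_u$ be the diffeomorphisms given by Gray's theorem. Write $\lambda^u=\psi_u^*\lambda_{H^u}=e^{g_u}\lambda_0$, and let $\mathcal R_u$ be the Reeb field of $\lambda^u$. Gray's construction gives $\partial_ug_u=\big(\psi_u^*\partial_u\lambda_{H^u}\big)(\mathcal R_u)$. Put $w_u=(\partial_uh_{H^u})\circ\psi_u$. Since $\partial_u\hat H^u\ge-2E$, inequality \eqref{reeb} yields
\[
\partial_ug_u-dw_u(\mathcal R_u)\ge-4E/\tau .
\]
Fix $u$, and let $\varphi^\eta$ be the flow of the contact vector field $X$ with $\lambda^u(X)=-w_u$. Then $\mathcal L_X\lambda^u=-dw_u(\mathcal R_u)\lambda^u$, so
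\[
(\varphi^\eta)^*\lambda^{u+\eta}=e^{g}\lambda^u\qquad\text{with}\qquad g\ge-4E\eta/\tau-O(\eta^2)
\]
for small $\eta>0$, uniformly in $u$. Hence $c(\lambda^{u+\eta})\ge e^{-4E\eta/\tau-O(\eta^2)}c(\lambda^u)$. Chain these inequalities over a partition of $[0,1]$ and let its mesh tend to zero.
\end{proof}

In particular, $\mathbf c$ is nondecreasing along admissible increasing paths.

\begin{claim}\label{finger}
There is $\delta\in(0,1)$, depending on $c$, such that $\mathbf c(Mb_\delta)=c(\lambda_0)$ for all $M\ge0$.
\end{claim}

\begin{proof}
Let $T=c(\lambda_0)+1$. The orbit through the core is not closed. So for small $\delta$, no Reeb trajectory of $\lambda_0$ of length at most $T$ runs from $\{1\}\times\overline{B(2\delta)}$ to $\{0\}\times\overline{B(2\delta)}$. The form $\lambda_{Mb_\delta}$ equals $\lambda_0$ outside the tube $[0,1]\times B(2\delta)$, and every orbit that meets the tube crosses it from one end to the other. Hence closed orbits of period at most $T$ avoid the tube, and $\Spec(\lambda_{Mb_\delta})\cap[0,T]$ is a null set independent of $M$. The continuous function $M\mapsto\mathbf c(Mb_\delta)$ starts at $c(\lambda_0)<T$, so it is constant.
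\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Take $G$ from Theorem \ref{key}, and let $\lambda=\psi^*\lambda_G$, where $\psi$ comes from Gray's theorem along the admissible path $uG$. The form $\lambda$ does not depend on any selector, and $\vol(\lambda)\ge V$ by \eqref{vol}.

Given a selector $c$, choose $\delta$ by Claim \ref{finger}. Theorem \ref{key} provides $M$ and an increasing path from $G$ to $Cb_1+Mb_\delta$, which is admissible because $\tau>4C$. Apply Claim \ref{mono} to the path $uG$, to this increasing path, and to the path $(1-u)Cb_1+Mb_\delta$. This gives
\[
c(\lambda_0)\le c(\lambda)=\mathbf c(G)\le\mathbf c(Cb_1+Mb_\delta)\le e^{4C/\tau}\,\mathbf c(Mb_\delta)\le(1+\eps)\,c(\lambda_0).
\]
Finally, a Weyl law would now imply $V\le\vol(\lambda)\le(1+\eps)^{m+1}\vol(\lambda_0)$, which is false for large $V$.
\end{proof}

\end{document}
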